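\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Claim}{Claim}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Int}{\operatorname{int}}

\title{Every group of type F is a retract of a group with a Z-structure.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every group with a finite classifying space is a retract of a group with a Z-structure in the sense of Bestvina. The larger group is the fundamental group of a closed aspherical manifold, and the Z-structure compactifies the universal cover to a disk. The retracts of groups with Z-structures are therefore exactly the finitely presented groups of type FP. In particular, a group with a Z-structure can have unsolvable word problem, or infinite asymptotic dimension. It also follows that the equivariance hypothesis cannot be removed from the Carlsson-Pedersen and Farrell-Lafont theorems on the Novikov conjecture without proving their conclusion for all groups of type F.
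\end{abstract}

\section{Introduction.}

A \emph{Z-structure} on a discrete group $\Gamma$, as defined by Bestvina [1], is a pair $(\bar Y,Z)$ with the following properties:
\begin{itemize}
\item $\bar Y$ is a compact Euclidean retract.
\item $Z$ is a Z-set: it is closed, and there is a homotopy of $\bar Y$ which starts at the identity and misses $Z$ at all positive times.
\item $\Gamma$ acts freely, properly and cocompactly on $Y=\bar Y-Z$.
\item (Null condition.) The translates of any compact subset of $Y$ have diameters tending to zero in $\bar Y$.
\end{itemize}
Farrell and Lafont [15] call this an \emph{EZ-structure} when the action extends to $\bar Y$. The case in which $\bar Y$ is a disk and $Z$ is its boundary sphere is the condition (*) of Farrell-Hsiang [14]. Groups with an EZ-structure satisfy the Novikov conjecture ([6], [15]).

A group with a Z-structure is of \emph{type F}, meaning that it has a finite classifying space. Bestvina asked about the converse, and [15] ends with the equivariant form of his question. Z-structures have been built from various kinds of nonpositive curvature ([2], [13], [24]). There are also combination theorems ([8], [18], [27]), but these require a Z-structure on each constituent group. The closest earlier result about an \emph{arbitrary} group $G$ of type F is due to Guilbault [17]. He shows that $G\times\Z$ has a weak Z-structure, that is, one without the null condition. The null condition is the axiom which involves the geometry of the group, and which the applications to the Novikov conjecture use.

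Our main theorem obtains all four axioms with no geometric hypothesis on $G$. It answers Bestvina's question affirmatively up to retracts.

\begin{Thm}
For a group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ is finitely presented and of type FP.
\item $G$ is a retract of a group with a Z-structure.
\item $G$ is a retract of the fundamental group of a closed aspherical manifold whose universal cover is the interior of a Z-structure $(\D^k,S^{k-1})$.
\end{enumerate}
In particular, (2) and (3) hold for every group of type F.
\end{Thm}

The proof goes through the following notion. Let $M$ be a closed aspherical PL manifold of dimension $n$, and give its universal cover $X$ a lifted path metric $d$.

\begin{Def}
A \emph{direction map} for $M$ is a continuous map $\vartheta:X-\{p\}\to S^{n-1}$, for some $p\in X$, such that:
\begin{itemize}
\item[(D1)] in some chart $\R^n\subset X$ with origin $p$, we have $\vartheta(x)=x/|x|$.
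\item[(D2)] for every open round disk $D\subset S^{n-1}$ of radius less than $\pi$, the set $E(D)=\vartheta^{-1}(D)$ is contractible.
\item[(D3)] for every $\epsilon>0$ there is a compact set $K\subset X$ such that $\angle(\vartheta(x),\vartheta(x'))\le\epsilon$ whenever $x\notin K$ and $d(x,x')\le 1$.
\end{itemize}
\end{Def}

Note that (D2) concerns entire cones. It assumes nothing about their topology near infinity, which is what a Z-structure has to control. Theorem 1.1 is a consequence of the next two results.

\begin{Thm}
Let $M$ be obtained by Davis' reflection group trick from a compact aspherical PL manifold with nonempty boundary. Then $M$ has a direction map.
\end{Thm}

\begin{Thm}
Let $M$ be a closed aspherical PL manifold of dimension $n\ge3$ with a direction map. Let $P$ be a closed nonpositively curved Riemannian manifold of dimension $m>n$. Then the universal cover of $M\times P$ is the interior of a Z-structure $(\D^{n+m},S^{n+m-1})$ on $\pi_1(M\times P)$.
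\end{Thm}

Here is why the geometry of $G$ never enters. The universal cover of Davis' manifold is tiled by copies of a contractible manifold on which $G$ acts. Seen from a generic point, the core of each tile lies in a single direction. Poincar\'e duality then determines the homology of the cones near infinity, and a shear along $P$ removes the fundamental group that remains.

We record three applications.

\begin{Cor}
There are closed aspherical $9$-manifolds whose fundamental groups have a Z-structure $(\D^9,S^8)$ and any prescribed one of the following properties:
\begin{itemize}
\item the word problem is unsolvable.
\item the asymptotic dimension is infinite, and there is no coarse embedding in Hilbert space.
\end{itemize}
\end{Cor}

\begin{Cor}
Suppose that the assembly map $H_*(B\Gamma;\mathbf L(\Z))\to L_*(\Z\Gamma)$ is injective (respectively rationally injective, or bijective) whenever $\Gamma$ has a Z-structure. Then it has the same property for every group of type F. The same holds in algebraic K-theory.
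\end{Cor}

\begin{Cor}
If $M^n$ is obtained by the reflection group trick, then its universal cover admits a proper Lipschitz map of degree one to $\R^n$.
\end{Cor}

The last corollary applies to Sapir's manifolds containing expanders [26]. For comparison, Dranishnikov [12] proved stable hypersphericity assuming finite asymptotic dimension or a coarse embedding in Hilbert space.

Theorem 1.2 is proved in Section 2, Theorem 1.3 in Sections 3 and 4, and the remaining statements in Section 5. Several ingredients come from earlier work:
\begin{itemize}
\item The reflection trick is due to Davis [9]. Geodesic projection to a small sphere in a singular CAT(0) space was studied by Davis-Januszkiewicz [11].
\item Pulling back a boundary along a proper map goes back to [1] and is used in [15]. Logarithmic compression of a nonpositively curved factor is used in [19].
\item Improving local connectivity by making a map oscillate is an idea of Bestvina, Walsh and Wilson from the theory of $UV^k$ maps (see [5]).
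\end{itemize}
Our Z-structures are not equivariant. We comment on this in Section 6.

\section{The reflection trick produces a direction map.}

We first recall the construction; see Section 11.1 of [10]. Let $N$ be a compact connected aspherical PL $n$-manifold with nonempty boundary, and put $G=\pi_1(N)$. Choose a flag triangulation $L$ of $\partial N$, with vertex set $S$. The \emph{mirror} of $s\in S$ is its closed star in the barycentric subdivision of $L$. Gluing copies of $N$ indexed by $(\Z/2)^S$ along mirrors gives a closed PL manifold $M$, which retracts onto $N$.

Let $\tilde L$ be the induced triangulation of the boundary of the universal cover $\tilde N$. It is a locally finite flag complex. Let $W$ be the associated right-angled Coxeter group, which has one generator for each vertex of $\tilde L$. The universal cover of $M$ is
$$X=(W\times\tilde N)/\!\sim,$$
again glued along mirrors. It is contractible. The group $W\rtimes G$ acts on it properly and cocompactly, and contains $\pi_1(M)$ with finite index.

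Replacing $\tilde N$ by the cone on $\tilde L$ gives the Davis complex
$$\Sigma=(W\times \mathrm{Cone}(\tilde L))/\!\sim.$$
This is an $n$-dimensional CAT(0) cube complex. Its vertices are the cone points, and every vertex link is $\tilde L$ ([10], Chapter 12). We always use the metric topology on $\Sigma$. Since $\tilde L$ is locally finite, a point which is not a vertex lies in only finitely many cubes. A vertex may lie in infinitely many.

Choose a collar of $\partial N$. Map $\tilde N$ to $\mathrm{Cone}(\tilde L)$ by sending collar lines to cone lines, and the complement of the collar to the cone point. This induces a continuous $(W\rtimes G)$-equivariant map $q:X\to\Sigma$ with the following properties:
\begin{itemize}
\item $q$ is a homeomorphism over the complement of the vertex set $\Sigma^0$.
\item The preimage of a ball of radius less than $1/2$ about a vertex is contractible, since it deformation retracts to a copy of $\tilde N$.
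\item For each cube $c$, the set $q^{-1}(c-\Sigma^0)$ has compact closure. Indeed, it is covered by finitely many sets of the form (simplex)$\,\times\,$(collar interval).
\item The $q$-images of unit balls have uniformly bounded diameter, by cocompactness.
\end{itemize}

\begin{Lem}[Preimages of open sets]
If $O\subset\Sigma$ is open and contractible, then so is $q^{-1}(O)$.
\end{Lem}

\begin{proof}
By Theorem 6 of McCord [22], a map is a weak homotopy equivalence if it is one over each member of a basis of its target. The open subsets of $O$ containing no vertex, together with the small balls about vertices in $O$, form a basis of $O$. The map $q$ is a homotopy equivalence over each of them. So $q^{-1}(O)$ is weakly contractible. Being open in a manifold, it is contractible.
\end{proof}

Let $p$ be the center of an $n$-cube of $\Sigma$. We use $q$ to identify the interior of this cube with an open subset of $X$.

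\begin{Lem}[Geodesics up to their first vertex]
For each $R$ there is a finite subcomplex $\Sigma_R$ with the following property. If a geodesic segment starts at $p$, has length at most $R$, and contains no vertex except possibly its endpoint, then it lies in $\Sigma_R$.
\end{Lem}

\begin{proof}
The cells of $\Sigma$ have finitely many shapes. So there is an integer $k(R)$ such that every geodesic of length at most $R$ is a concatenation of at most $k(R)$ segments, each contained in a cube ([4], I.7.28). For the geodesics under consideration, consecutive cubes share a point which is not a vertex. A given cube shares such a point with only finitely many cubes. Hence only finitely many cubes can be reached from $p$ in $k(R)$ steps.
\end{proof}

\begin{proof}[Proof of Theorem 1.2]
For $y\in\Sigma-\{p\}$, let $\theta(y)\in S^{n-1}$ be the initial direction of the geodesic $[p,y]$. This is continuous, because geodesics in a CAT(0) space depend continuously on their endpoints. Put $\vartheta=\theta\circ q$. Property (D1) is clear.

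Sliding along geodesics through $p$ deformation retracts $\theta^{-1}(D)$ onto a copy of $D$ in a small sphere about $p$. So (D2) follows from Lemma 2.1.

For (D3), let $C$ bound the diameters of the $q$-images of closed unit balls, and fix $\epsilon>0$. By the CAT(0) inequality there is an $R_0$ such that the required estimate holds whenever $q(x)$ is farther than $R_0$ from $p$. Put $R=R_0+C$, and let $K$ be the closed unit neighborhood of the closure of $q^{-1}(\Sigma_R-\Sigma^0)$. This set is compact.

Suppose that $x\notin K$ and that $q(x)$ is within $R_0$ of $p$. Let $x'$ lie in the closed unit ball about $x$. The geodesic $[p,q(x')]$ has length at most $R$. If it contained no vertex, Lemma 2.2 would give $q(x')\in\Sigma_R-\Sigma^0$, contrary to $x\notin K$. So it contains a vertex, and the first one lies in $\Sigma_R$. Thus $\vartheta(x')$ is the direction of a vertex of $\Sigma_R$. It follows that $\vartheta$ takes only finitely many values on the ball. The ball is connected, so $\vartheta$ is constant on it.
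\end{proof}

\section{A direction map gives a controlled homology equivalence.}

In this section and the next, $M$ is any closed aspherical PL $n$-manifold with a direction map $\vartheta$. We write $B(A,r)$ for the open $r$-neighborhood of a point or subset $A$ of Euclidean space. Reduced homology is taken with integer coefficients and includes degree $-1$. So an inclusion which is zero on reduced homology has nonempty target.

\begin{Prop}
There is a proper map $F:X\to\R^n$ such that, for all $y\in\R^n$ and $r\ge1$:
\begin{itemize}
\item[(F1)] $|F(x)-F(x')|\le4$ whenever $d(x,x')\le1$.
\item[(F2)] the inclusion $F^{-1}B(y,r)\to F^{-1}B(y,30r)$ is zero on reduced homology.
\item[(F3)] the inclusion $F^{-1}B(y,r)\to F^{-1}B([0,y],30r)$ is null-homotopic, where $[0,y]$ is the straight segment.
\end{itemize}
\end{Prop}

Let $\Omega$ be the open unit ball in the chart of (D1). If $D$ is as in (D2), then $E(D)-\bar\Omega$ is contractible, since a radial push in the chart shows that it is homotopy equivalent to $E(D)$. The set $E(D)\cup\Omega$ is also contractible, being the union of two contractible open sets with contractible intersection. The key step is the following lemma.

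\begin{Lem}[Cones are acyclic at infinity]
Let $D,D'$ be open round disks of radius less than $\pi$ with $\bar D\subset D'$, and let $K\supset\bar\Omega$ be compact. For all sufficiently large compact sets $K'\supset K$:
\begin{itemize}
\item[(a)] the inclusion $E(D)\cap K\to E(D')\cap K'$ is null-homotopic.
\item[(b)] the inclusion $E(D)-K'\to E(D')-K$ is zero on reduced homology.
\end{itemize}
\end{Lem}

\begin{proof}
For (a), push $E(D)\cap K$ radially out of $\Omega$. The result has compact closure in the contractible set $E(D')$, so it contracts inside a compact subset of $E(D')$.

For (b), consider the sets
$$A'=X-E(D'),\qquad O=E(S^{n-1}-\bar D)\cup\Omega,\qquad A=X-\big(E(D)-\bar\Omega\big).$$
Then $A$ and $A'$ are closed, $O$ is contractible, and $p\in A'\subset O\subset A$. Contract $K\cap A'$ to $p$ inside $O$. Since $X$ is an absolute retract, this extends to a contraction of $K$ to $p$ inside $X$. If $K'$ contains the image of the contraction, then the inclusion
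$$(K,K\cap A')\longrightarrow(K',K'\cap A)$$
is null-homotopic as a map of pairs. It therefore induces zero on \v Cech cohomology.

For a compact pair $(K_1,K_2)$ in the oriented $n$-manifold $X$, duality gives isomorphisms
$$\check H^{n-i}(K_1,K_2)\cong H_i(X-K_2,X-K_1),$$
which are natural for inclusions of pairs ([3], VI.8.3). By excision, and because $X-A$ and $X-A'$ are contractible, we obtain
\begin{align*}
\check H^{n-i}(K',K'\cap A)&\cong H_i(X-A,\;X-A-K')\cong\tilde H_{i-1}(E(D)-K'),\\
\check H^{n-i}(K,K\cap A')&\cong H_i(X-A',\;X-A'-K)\cong\tilde H_{i-1}(E(D')-K).
\end{align*}
Under these isomorphisms, restriction in cohomology corresponds to the inclusion in (b).
\end{proof}

\begin{proof}[Proof of Proposition 3.1]
Both conclusions of Lemma 3.1 persist if $D$ is shrunk or $D'$ is enlarged. Fix $k\ge1$, and consider all concentric pairs $D,D'$ whose radii satisfy $s+1/k\le s'\le1$. By compactness, there are finitely many pairs $\bar D_j\subset D_j'$ such that each of these satisfies $D\subset D_j$ and $D_j'\subset D'$ for some $j$. So, given $K$, one set $K'$ works for all of them.

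We can therefore choose compact sets $\bar\Omega=X_0\subset X_1\subset\cdots$ such that:
\begin{itemize}
\item $\Int X_{k+1}$ contains the closed unit neighborhood of $X_k$, and $X_k$ contracts in $X_{k+1}$.
\item for $k\ge1$, (D3) holds with $\epsilon=1/k$ and $K=X_k$.
\item for $k\ge1$, Lemma 3.1 holds with $K=X_k$ and $K'=X_{k+1}$, for all concentric disks with radii $s+1/k\le s'\le1$.
\end{itemize}
Choose a continuous function $\rho$ which vanishes on $X_0$ and satisfies $k\le\rho\le k+1$ on $X_{k+1}-X_k$. Define
$$F(x)=\rho(x)\,\vartheta(x),\qquad F(p)=0.$$
This map is continuous and proper.

Let $d(x,x')\le1$. If $x\in X_{k+1}-X_k$ with $k\ge1$, then $|\rho(x)-\rho(x')|\le2$, so
$$|F(x)-F(x')|\le2+(k+1)/k\le4.$$
If $x\in X_1$, then $|F(x)|\le1$ and $|F(x')|\le2$. This proves (F1).

For (F2) and (F3), put $t=|y|$. Suppose first that $t<4r+8$. Then $F^{-1}B(y,r)\subset X_k$ for $k=\lceil5r+8\rceil$. This set contracts in $X_{k+1}$, and $F(X_{k+1})\subset B(y,9r+19)\subset B(y,30r)$. Both statements follow.

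Now suppose that $t\ge4r+8$. Put $a=\lfloor t-r\rfloor$ and $b=\lceil t+r\rceil+1$. Let $D$ and $D'$ be the disks about $y/t$ of radii $2r/t$ and $(2r+2)/t$. Since $a-1\ge t/2$, the difference of the radii is at least $1/(a-1)$. Consider the open sets
$$Q=E(D)\cap(\Int X_b-X_a),\qquad Q'=E(D')\cap(\Int X_{b+2}-X_{a-1}).$$
We have $F^{-1}B(y,r)\subset Q$. On $Q'$ we have $|\rho-t|<r+4$, so $F(Q')\subset B(y,3r+6)$.

The contractible set $E(D)$ is the union of the open sets $E(D)\cap\Int X_b$ and $E(D)-X_a$, which intersect in $Q$. The Mayer-Vietoris sequence gives
$$\tilde H_*(Q)\cong\tilde H_*(E(D)\cap\Int X_b)\oplus\tilde H_*(E(D)-X_a),$$
and there is a compatible splitting for $Q'$. The inclusion $Q\to Q'$ is zero on the first summand by Lemma 3.1(a), and on the second by Lemma 3.1(b). This proves (F2).

Finally, $Q$ contracts in $E(D')\cap X_{b+1}$. On this set $\rho\le t+r+3\le2t$. So its image under $F$ is within distance $(4r+4)+(r+3)<30r$ of $[0,y]$. This proves (F3).
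\end{proof}

\section{Shearing produces a Z-structure.}

Property (F2) says that cycles can be filled with bounded control. For loops we only have (F3), where the null-homotopy may travel all the way along $[0,y]$. We will use the factor $P$ to compensate for this travel.

Identify the universal cover $\tilde P$ with $\R^m$ by the homeomorphism
$$\exp(\xi)\longmapsto\log(1+|\xi|)\,\xi/|\xi|,$$
where $\exp$ is the exponential map at a base point. The universal cover of $M\times P$ is then $Y=X\times\R^m$, and we equip it with the lifted product metric. Write $u\in\R^m$ as $u=(v,w)\in\R^n\times\R^{m-n}$, and define
$$\gamma(v,w)=(1+|w|^2)\,(\sin v_1,\dots,\sin v_n).$$
The shear $\Theta(y,u)=(y+\gamma(u),u)$ is a homeomorphism of $\R^{n+m}$. Our compactification will be pulled back along the proper map
$$f:Y\to\R^{n+m},\qquad f(x,u)=\Theta(F(x),u)=(F(x)+\gamma(u),\,u).$$

\begin{Lem}[Bounded oscillation]
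The $f$-images of unit balls of $Y$ have uniformly bounded diameter.
\end{Lem}

\begin{proof}
The map $\exp^{-1}$ is $1$-Lipschitz. So our identification $\tilde P\to\R^m$ has derivative of norm at most $R/(e^R-1)$ at points with $|u|=R$. The derivative of $\gamma$ is $O(1+R^2)$ there. Hence $u\mapsto(\gamma(u),u)$ is Lipschitz on $\tilde P$. Combine this with (F1).
\end{proof}

\begin{Lem}[Filling cycles]
There is a constant $C$ such that, for every nonempty convex open set $V\subset\R^{n+m}$, the inclusion $f^{-1}(V)\to f^{-1}B(V,C)$ is zero on reduced homology.
\end{Lem}

\begin{proof}
Triangulate $X$ and $\R^n$ with simplices of bounded diameter. Measure the position of a chain of $X$ by the image of its support under $F$. By (F1), simplices have images of bounded diameter. Call a homomorphism of simplicial chain groups \emph{bounded} if it moves the position of each simplex a uniformly bounded distance.

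There are bounded augmentation-preserving chain maps
$$\phi:C_*(X)\to C_*(\R^n),\qquad\sigma:C_*(\R^n)\to C_*(X),$$
and a bounded chain homotopy $T$ with $\partial T+T\partial=1-\sigma\phi$. These are constructed by induction on dimension. At each step one must fill a reduced cycle positioned in a ball of bounded radius by a chain positioned in a concentric ball of bounded radius. This is clear in $\R^n$, and follows from (F2) in $X$. The dimension is finite, so the bounds are uniform.

Now triangulate $\R^m$ so finely that both $u$ and $\gamma(u)$ vary by at most $1$ on each simplex. Give $X\times\R^m$ and $\R^n\times\R^m$ the product cell structures, and measure positions in $\R^{n+m}$ by $f$ and $\Theta$ respectively. All cells have images of bounded diameter. Since $\Theta$ is a translation on each slice $\R^n\times\{u\}$, the maps $\phi\otimes1$, $\sigma\otimes1$ and $T\otimes1$ are bounded.

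A reduced cycle in $f^{-1}(V)$ is homologous, in the union of the cells meeting $f^{-1}(V)$, to a cellular cycle $z$. The cycle $(\phi\otimes1)z$ lies in $\Theta^{-1}B(V,C_1)$ for a constant $C_1$. This set is contractible, so $(\phi\otimes1)z=\partial z'$ for a cellular chain $z'$ made of cells which meet it. Then
$$z=\partial\big((\sigma\otimes1)z'+(T\otimes1)z\big).$$
The chain on the right is positioned within a distance of $V$ which does not depend on $z$ or $V$.
\end{proof}

The next lemma is the reason for our choice of $\gamma$. It says that the whole segment $[0,y]$ can be compensated by a comparatively short motion in $\R^m$.

\begin{Lem}[Lifting segments]
Let $y\in\R^n$ and $u_0\in\R^m$, and put $z=y+\gamma(u_0)$. There is a path $\beta:[0,1]\to\R^m$ with $\beta(1)=u_0$ such that, for all $t$,
$$\gamma(\beta(t))=z-ty\qquad\text{and}\qquad|\beta(t)-u_0|\le\sqrt{|z|}+\pi\sqrt n.$$
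\end{Lem}

\begin{proof}
Write $u_0=(v,w)$. Since $m>n$, there is a unit vector $e\in\R^{m-n}$ with $w=|w|e$. Put $w(t)=w+\sqrt{(1-t)|z|}\,e$. Each coordinate of the vector
$$z-ty=(1-t)z+t\gamma(u_0)$$
has absolute value at most $(1-t)|z|+t(1+|w|^2)\le1+|w(t)|^2$. So $(z-ty)/(1+|w(t)|^2)$ is a path in $[-1,1]^n$, and it ends at $(\sin v_1,\dots,\sin v_n)$.

For each $i$, choose an interval of length $\pi$ which contains $v_i$ and which the sine function maps homeomorphically onto $[-1,1]$. Lifting the $i$-th coordinate to this interval gives a path $v(t)$ with $v(1)=v$ and $|v(t)-v|\le\pi\sqrt n$. Take $\beta(t)=(v(t),w(t))$.
\end{proof}

\begin{Lem}[Filling loops]
There is a constant $C$ such that, for every convex open set $V\subset\R^{n+m}$, each loop in $f^{-1}(V)$ is null-homotopic in $f^{-1}(V^+)$, where
$$V^+=\bigcup_{\zeta\in V}B\big(\zeta,\,C+\sqrt{|\zeta|}\big).$$
\end{Lem}

\begin{proof}
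We first treat a loop of the form $(\lambda,u_0)$, where $u_0$ is constant and $\lambda$ lies in $F^{-1}B(y,r)$ with $r\ge1$. Put $\zeta=\Theta(y,u_0)=(z,u_0)$, and let $\beta$ be the path from Lemma 4.3.

By (F3), $\lambda$ extends to a map $\delta:\D^2\to F^{-1}B([0,y],30r)$. For each $e\in\D^2$, the set of $t\in[0,1]$ with $|F\delta(e)-ty|<30r$ is a nonempty interval. It contains $1$ when $e\in\partial\D^2$, and the condition is open in $e$. A partition of unity therefore gives a continuous function $\mu:\D^2\to[0,1]$, equal to $1$ on $\partial\D^2$, with $|F\delta-\mu y|<30r$. The map $(\delta,\beta\circ\mu):\D^2\to Y$ fills our loop, and
$$f(\delta,\beta\circ\mu)=\big(z+(F\delta-\mu y),\;\beta\circ\mu\big).$$
So the image of this filling is within $30r+\pi\sqrt n+\sqrt{|\zeta|}$ of $\zeta$.

Now let $(\lambda_1,\lambda_2)$ be any loop in $f^{-1}(V)$. The loop $(F\lambda_1,\lambda_2)$ lies in the contractible set $\Theta^{-1}(V)$, so it extends to a map $(g_1,g_2):\D^2\to\Theta^{-1}(V)$. Triangulate $\D^2$ so that $g_1$, $g_2$ and $\gamma\circ g_2$ vary by less than $1$ on each triangle. We use (F2), in degrees $-1$ and $0$, to extend $\lambda_1$ over the $1$-skeleton:
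\begin{itemize}
\item Send each interior vertex $e$ to a point of $F^{-1}B(g_1(e),30)$.
\item The endpoints of an interior edge $[e,e']$ now go to $F^{-1}B(g_1(e),31)$. Join their images by a path in $F^{-1}B(g_1(e),930)$.
\end{itemize}
Then $(\lambda_1,g_2)$ extends our loop over the $1$-skeleton.

Consider a triangle with a vertex $e$. On its boundary, $\lambda_1$ lies in $F^{-1}B(g_1(e),931)$. Homotope the second coordinate to the constant $g_2(e)$ within the image of the triangle under $g_2$. This moves the $f$-image by at most $2$. We are left with a loop of the special form above, with $r=931$ and $\zeta=\Theta(g_1(e),g_2(e))\in V$. Hence every triangle can be filled in $f^{-1}(V^+)$, for a constant $C$ depending only on $n$.
\end{proof}

\begin{proof}[Proof of Theorem 1.3]
Compactify $\R^{n+m}$ radially by the sphere $Z=S^{n+m-1}$. Let $\bar Y$ be the closure of the graph of $f$ in $(Y\cup\infty)\times(\R^{n+m}\cup Z)$, where $Y\cup\infty$ is the one-point compactification. This is a compact, metrizable, finite dimensional space in which $Y$ is dense. The map $f$ is proper, and by (F2) its image comes within distance $30$ of every point. So $\bar Y-Y$ is a copy of $Z$.

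A point $\xi\in Z$ has a neighborhood basis whose members meet $Y$ in the sets $f^{-1}(V_s)$, where
$$V_s=\{\zeta:\ \angle(\zeta,\xi)<s,\ \langle\zeta,\xi\rangle>1/s\},\qquad0<s<\pi/2.$$
These sets are convex. We verify the required properties in four claims.

\begin{Claim}[Null condition]
The translates of a compact subset of $Y$ under $\pi_1(M\times P)$ have diameters tending to zero in $\bar Y$.
\end{Claim}

The translates leave every compact set, so their $f$-images do as well. By Lemma 4.1 these images have bounded diameter. Hence the translates become small in both factors of $(Y\cup\infty)\times(\R^{n+m}\cup Z)$.

\begin{Claim}[Local connectivity]
For each $k\ge0$ and each neighborhood $U$ of $\xi\in Z$, there is a neighborhood $U'\subset U$ of $\xi$ such that every map $S^k\to U'\cap Y$ is null-homotopic in $U\cap Y$.
\end{Claim}

Given $s$, the set $V_{s'}^+$ is contained in $V_s$ for all small $s'$, because $C+\sqrt{|\zeta|}$ is sublinear in $|\zeta|$. By Lemmas 4.2 and 4.4, we can therefore choose $U'$ so that $U'\cap Y\to U\cap Y$ is zero on reduced homology and kills all loops. This settles the cases $k=0$ and $k=1$.

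The remaining cases follow by the usual Hurewicz argument for local connectivity (compare [20]). Let $k\ge2$, and assume the claim in lower degrees. Applying it $k$ times gives an open neighborhood $U_1$ such that the $(k-1)$-skeleton of a triangulation of $U_1\cap Y$ is null-homotopic in $U\cap Y$. Let $A$ be the result of attaching to $U_1\cap Y$ the cone on this skeleton. Then $A$ is $(k-1)$-connected, and the inclusion $U_1\cap Y\to U\cap Y$ extends over $A$. Choose $U'$ so that $U'\cap Y\to U_1\cap Y$ is zero on $H_k$. A $k$-sphere in $U'\cap Y$ is null-homologous in $A$. By the Hurewicz theorem it is null-homotopic in $A$, and hence in $U\cap Y$.

\begin{Claim}[Z-set]
$\bar Y$ is a Euclidean retract, and $Z$ is a Z-set in $\bar Y$.
\end{Claim}

We use Proposition 2.1 of Bestvina-Mess [2]. It states that if $Z$ is a closed nowhere dense subset of a finite dimensional compactum $\bar Y$, the complement $\bar Y-Z$ is an ANR, and the condition in Claim 2 holds, then $\bar Y$ is an ANR and $Z$ is a Z-set. It follows that $\bar Y$ is homotopy equivalent to $Y$, and so is contractible. A compact, finite dimensional, contractible ANR is a Euclidean retract.

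\begin{Claim}[Disk]
The pair $(\bar Y,Z)$ is homeomorphic to $(\D^{n+m},S^{n+m-1})$.
\end{Claim}

By the \v Cernavskii-Seebeck theorem, a Z-compactification of an open manifold of dimension at least $6$, whose remainder is a closed manifold of one dimension less, is a manifold with that remainder as its boundary. See [16], or Theorem 3.4.2 of [25], which is used for the same purpose in [15]. Here $n+m\ge7$. So $\bar Y$ is a compact contractible manifold with simply connected boundary, and the topological h-cobordism theorem shows that it is a disk.

The deck action on $Y$ is free, proper and cocompact. Together with the four claims, this proves the theorem.
\end{proof}

\section{Retracts of groups with Z-structures.}

\begin{proof}[Proof of Theorem 1.1]
It is clear that (3) implies (2).

Suppose that $G$ is a retract of a group $\Gamma$ with a Z-structure. Then $\Gamma$ has a classifying space which is a compact ANR, and hence a finite one by West [29]. So $BG$ is finitely dominated. By Wall [28], this is equivalent to (1).

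Conversely, suppose that $BG$ is finitely dominated. By Mather [21], $BG\times S^1$ has the homotopy type of a finite complex. Since $G$ is a retract of $G\times\Z$, we may assume that $G$ is of type F. Let $N$ be a regular neighborhood of a finite simplicial model of $BG$ in some $\R^n$ with $n\ge3$, and let $M$ be obtained from $N$ by the reflection trick. Theorems 1.2 and 1.3 give a Z-structure of the required form for $M\times T^{n+1}$. This manifold retracts onto $N$, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollary 1.1]
Collins-Miller [7] give a finite aspherical $2$-complex whose fundamental group has unsolvable word problem. Sapir [26] gives one whose fundamental group has infinite asymptotic dimension and does not coarsely embed in Hilbert space. These properties pass to finitely generated overgroups. A finite $2$-complex is homotopy equivalent to a compact $4$-dimensional handlebody $N$. Apply Theorems 1.2 and 1.3 with $n=4$ and $P=T^5$.
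\end{proof}

The same argument applies to the finite aspherical $2$-complex announced in the preprint [23]. Granting that result, there is a group $\Gamma$ with a Z-structure $(\D^9,S^8)$ for which $\mathbb F_2\Gamma$ is not directly finite.

\begin{proof}[Proof of Corollary 1.2]
Assembly maps are natural in the group. So if $G$ is a retract of $\Gamma$, the assembly map for $G$ is a retract of the one for $\Gamma$. Injectivity, rational injectivity and bijectivity all pass to retracts of homomorphisms. Now apply Theorem 1.1.
\end{proof}

\begin{proof}[Proof of Corollary 1.3]
Let $F=\rho\vartheta$ be the map of Proposition 3.1. Choose a proper function $\rho_0$ which equals $|x|$ on $\bar\Omega$ and is at least $1$ elsewhere. Interpolating linearly between $\rho$ and $\rho_0$ gives a proper homotopy from $F$ to $\rho_0\vartheta$. The latter map is a homeomorphism over the open unit ball, so $F$ has degree one for a suitable orientation.

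Lift a triangulation of $M$ to $X$. Take the map which agrees with $F$ on the vertices and is affine on simplices. By (F1) it is Lipschitz and lies at bounded distance from $F$. So it is also proper of degree one.
\end{proof}

\section{Concluding remarks.}

Theorem 1.1 places a Z-structure on a group which retracts onto $G$, and not on $G$ itself. Moreover the compactification depends on the point $p$ and on the shear, and the action need not extend to it. So we do not obtain EZ-structures, and we do not settle the question in [15] about torsion-free subgroups of finite index in $SL_n(\Z)$. By Corollary 1.2 and its proof, an equivariant version of Theorem 1.1 would extend the Novikov theorem of [6] and [15] to all groups of type F. Which groups of type F are retracts of groups with EZ-structures?

Theorem 1.3 has a converse. If the universal cover of $M$ is the interior of a Z-structure $(\D^n,S^{n-1})$, then radial projection from the center of the disk is a direction map. Thus, for a closed aspherical PL manifold $M$, some product $M\times T^k$ has such a Z-structure if and only if some product $M\times T^k$ has a direction map. In view of [12], it is natural to ask whether this always happens when $\pi_1(M)$ has finite asymptotic dimension.

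Finally, the hypothesis $m>n$ is used only in Lemma 4.3. It would be interesting to know whether a single circle factor suffices in Theorem 1.3.

\section{Bibliography}

\begin{enumerate}
\renewcommand{\labelenumi}{[\arabic{enumi}]}
\item Bestvina, M. \emph{Local homology properties of boundaries of groups}. Michigan Math. J. 43 (1996), 123--139.
\item Bestvina, M. \& Mess, G. \emph{The boundary of negatively curved groups}. J. Amer. Math. Soc. 4 (1991), 469--481.
\item Bredon, G.E. \emph{Topology and geometry}. Grad. Texts in Math. 139, Springer, 1993.
\item Bridson, M. \& Haefliger, A. \emph{Metric spaces of non-positive curvature}. Springer, 1999.
\item Bryant, J., Ferry, S. \& Mio, W. \emph{$UV^k$-mappings on homology manifolds}. Algebr. Geom. Topol. 13 (2013), 2141--2170.
\item Carlsson, G. \& Pedersen, E.K. \emph{Controlled algebra and the Novikov conjectures for K- and L-theory}. Topology 34 (1995), 731--758.
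\item Collins, D.J. \& Miller, C.F. \emph{The word problem in groups of cohomological dimension 2}. In Groups St Andrews 1997 in Bath, I, London Math. Soc. Lecture Note Ser. 260 (1999), 211--218.
\item Dahmani, F. \emph{Classifying spaces and boundaries for relatively hyperbolic groups}. Proc. London Math. Soc. 86 (2003), 666--684.
\item Davis, M.W. \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}. Ann. of Math. 117 (1983), 293--324.
\item Davis, M.W. \emph{The geometry and topology of Coxeter groups}. Princeton Univ. Press, 2008.
\item Davis, M.W. \& Januszkiewicz, T. \emph{Hyperbolization of polyhedra}. J. Differential Geom. 34 (1991), 347--388.
\item Dranishnikov, A.N. \emph{On hypersphericity of manifolds with finite asymptotic dimension}. Trans. Amer. Math. Soc. 355 (2003), 155--167.
\item Durham, M., Minsky, Y. \& Sisto, A. \emph{Asymptotically CAT(0) spaces, Z-structures, and the Farrell-Jones conjecture}. Preprint, 2025.
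\item Farrell, F.T. \& Hsiang, W.C. \emph{On Novikov's conjecture for nonpositively curved manifolds, I}. Ann. of Math. 113 (1981), 199--209.
\item Farrell, F.T. \& Lafont, J.-F. \emph{EZ-structures and topological applications}. Comment. Math. Helv. 80 (2005), 103--121.
\item Ferry, S. \emph{Homotoping $\epsilon$-maps to homeomorphisms}. Amer. J. Math. 101 (1979), 567--582.
\item Guilbault, C.R. \emph{Weak Z-structures for some classes of groups}. Algebr. Geom. Topol. 14 (2014), 1123--1152.
\item Guilbault, C.R., Healy, B.B. \& Pietsch, B. \emph{Group boundaries for semidirect products with $\Z$}. arXiv:2109.12208.
\item Guilbault, C.R., Moran, M. \& Schreve, K. \emph{Compressible spaces and EZ-structures}. arXiv:2007.07764.
\item Lacher, R.C. \emph{Cell-like mappings and their generalizations}. Bull. Amer. Math. Soc. 83 (1977), 495--552.
\item Mather, M. \emph{Counting homotopy types of manifolds}. Topology 4 (1965), 93--94.
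\item McCord, M.C. \emph{Singular homology groups and homotopy groups of finite topological spaces}. Duke Math. J. 33 (1966), 465--474.
\item OpenAI. \emph{A torsion-free group algebra that is not directly finite}. Preprint, 2026, github.com/openai/math.
\item Osajda, D. \& Przytycki, P. \emph{Boundaries of systolic groups}. Geom. Topol. 13 (2009), 2807--2880.
\item Quinn, F. \emph{Ends of maps, I}. Ann. of Math. 110 (1979), 275--331.
\item Sapir, M. \emph{A Higman embedding preserving asphericity}. J. Amer. Math. Soc. 27 (2014), 1--42.
\item Tirel, C.J. \emph{Z-structures on product groups}. Algebr. Geom. Topol. 11 (2011), 2587--2625.
\item Wall, C.T.C. \emph{Finiteness conditions for CW-complexes, I and II}. Ann. of Math. 81 (1965), 56--69, and Proc. Roy. Soc. Ser. A 295 (1966), 129--139.
\item West, J.E. \emph{Mapping Hilbert cube manifolds to ANR's: a solution of a conjecture of Borsuk}. Ann. of Math. 106 (1977), 1--18.
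\end{enumerate}

\end{document}
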